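# Modifications and extensions of $G$-bundles on the Fargues–Fontaine curve: nonemptiness and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary reductive group $G$, we determine when two $G$-bundles on the Fargues–Fontaine curve are related by a modification of type $\mu$. We also compute the dimension of the corresponding Newton stratum. Neither bundle need be semistable, and $\mu$ need not be minuscule. For quasi-split $G$ we solve the same two problems for parabolic reductions. For $\mathrm{GL}_n$ this gives a non-recursive classification of short exact sequences of vector bundles. As applications, we prove Chen's conjecture on the weakly admissible locus for all $\mu$, and we determine which Harder–Narasimhan strata meet which Newton strata.

## 1. Introduction

We study two questions about bundles on the Fargues–Fontaine curve.

1. When is a $G$-bundle $\mathcal E'$ a modification of type $\mu$ of a $G$-bundle $\mathcal E$? This is the nonemptiness problem for Newton strata in the $B_{\rm dR}^+$-Grassmannian, and for moduli of local shtukas between two arbitrary bundles.
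2. When does $\mathcal E$ have a parabolic reduction with a prescribed Levi bundle $\mathcal F$? For $\mathrm{GL}_n$ this is the extension problem that motivated Hong's classification of quotient bundles [H1].

### 1.1 Previous results

If one bundle is semistable, Question 1 is answered by a Kottwitz set [R, CS, CFS, V]. For two unstable bundles, the best result I know is Hong's recursive criterion for $G=\mathrm{GL}_n$ and minuscule $\mu$ [H3]. He notes that no explicit parametrization is known in general.

For $\mathrm{GL}_n$, extensions of semistable bundles were classified in [B+]. Hong [H2] and Chen–Tong [CT] then gave recursive criteria for arbitrary short exact sequences. For general $G$, Viehmann [V] treated semistable $\mathcal F$ of antidominant slope, and Gleason–Lourenço [GL] constructed semistable extensions. On $\mathbb P^1$, Lin–Lysek [LL] give an explicit criterion for short exact sequences.

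Chen [Ch, Conj. 5.2] conjectured which Newton strata meet the weakly admissible locus. Viehmann [V, Thm. 1.3] proved this for minuscule $\mu$.

We answer both questions without these restrictions, and we compute the dimensions.

### 1.2 Notation

Let $F/\mathbb Q_p$ be finite, with uniformizer $\pi$ and absolute Galois group $\Gamma$. Let $C\supset\bar F$ be complete and algebraically closed. Let $X$ be the curve attached to $(F,C^\flat)$, with its point $\infty$.

Let $G$ be quasi-split, with Borel subgroup $B=TU$, absolute roots $\Phi\supset\Phi^+\supset\Delta$, Weyl group $W$, and half-sum of positive roots $\rho$. Standard Levi and parabolic subgroups are defined over $F$. For a standard Levi subgroup $M$ we write $\Phi_M$, $\rho_M$, and so on, and $w_M$ for the longest element of $W_M$.

For a dominant cocharacter $\mu$, put $\mu^*=-w_G\mu$. Let $\mathrm{Wt}(\mu)\subset X_*(T)$ be the set of weights of the irreducible representation of the dual group with highest weight $\mu$. Put
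$$\Lambda=X_*(T)_\Gamma,\qquad \Lambda_M=\pi_1(M)_\Gamma .$$
We use one letter for a cocharacter and its images in these groups. The Galois average of $\lambda$ is $\lambda^\diamond$.

An $M$-bundle has a *degree* in $\Lambda_M$, equal to minus its Kottwitz invariant. A *type* is a pair $\tau=(M,\delta)$ with $\delta\in\Lambda_M$. Its *slope* $\nu$ is the $M$-central element of $X_*(T)^\Gamma_{\mathbb Q}$ with the same image as $\delta$ in $\Lambda_M\otimes\mathbb Q$. A *reduction of type $\tau$* is a reduction to the standard parabolic with Levi factor $M$ whose Levi bundle is semistable of degree $\delta$. In particular every $G$-bundle has a Harder–Narasimhan (HN) type. Define
$$\Lambda(\tau)=\{\lambda\in\Lambda:\ \lambda\mapsto\delta,\ \ \nu-\lambda^\diamond\in\mathbb Q_{\ge0}\Delta_M^\vee\}.$$
This set equals $\lfloor\tau\rfloor-\mathbb N\Delta_M^\vee$ for a unique element $\lfloor\tau\rfloor$, the best integral approximation of [HV]. For $\mathrm{GL}_n$, one obtains $\lfloor\tau\rfloor$ by rounding down the partial sums of $\nu$.

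For a closed point $x$, let $O_x$ be the completed local ring, $K_x$ its fraction field, and $t$ a uniformizer. Fix an $F$-embedding $\bar F\to O_x$, the natural one at $\infty$. Let $e$ be the base point of $G(K_x)/G(O_x)$, and put $e_\lambda=\lambda(t)^{-1}e$.

The modifications of $\mathcal E$ of type $\mu$ at $\infty$ are parametrized by $\mathrm{Gr}_\mu=G(O_\infty)e_\mu$. They have degree $\deg\mathcal E+\mu$. The *Newton stratum* $\mathrm{Gr}_\mu(\mathcal E,\mathcal E')$ is the locus where the modified bundle is isomorphic to $\mathcal E'$.

### 1.3 Results

Let $\tau=(M,\delta)$ and $\tau'=(L,\delta')$ be types with slopes $\nu$ and $\nu'$. For $w\in W$, put $\mathrm{Inv}(w)=\{\alpha>0:w^{-1}\alpha<0\}$.

**Definition.** A *solution* for $(\tau,\mu,\tau')$ consists of

- an element $w\in W^\Gamma$ that is shortest in $W_MwW_L$,
- elements $\lambda\in\Lambda(\tau)$, $\lambda'\in\Lambda(\tau')$ and $\eta\in\mathrm{Wt}(\mu)$,
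- integers $n_\alpha\ge0$ for $\alpha\in\mathrm{Inv}(w)$,

such that
$$w\lambda'=\lambda+\eta+\sum_{\alpha\in\mathrm{Inv}(w)}n_\alpha\alpha^\vee\quad\text{in }\Lambda. \tag{1}$$
With $H=M\cap{}^wL$ and $|n|=\sum n_\alpha$, its *value* is
$$d=\langle\rho,\mu+2\nu-\lambda-\lambda'\rangle+\langle2\rho_H,\lambda\rangle+|n|. \tag{2}$$

Translating $\lambda$ and $w\lambda'$ by the same coroot of $H$ does not change $d$. Pairing (1) with $2\rho-2\rho_M$ shows that there are finitely many solutions up to such translations.

**Main Theorem.** *Let $\mathcal E$ have HN type $\tau$, and let $\mu$ and $\tau'$ be arbitrary. Let $Y=Y(\mathcal E,\mu,\tau')$ parametrize a modification of $\mathcal E$ of type $\mu$ together with a reduction of type $\tau'$ of the modified bundle. If $(\tau,\mu,\tau')$ has no solution, then $Y$ is empty. Otherwise $Y$ has a $C$-point, and $\dim Y$ is the largest value of a solution.*

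For the diamonds below, dimension means Krull dimension, as in [B+, H1]; see §2. The theorem contains the answers to both questions.

**Theorem A.** *Let $\mathcal E,\mathcal E'$ have HN types $\tau,\tau'$. Then $\mathrm{Gr}_\mu(\mathcal E,\mathcal E')$ is nonempty if and only if $(\tau,\mu,\tau')$ has a solution. Its dimension is the largest value of a solution.*

**Theorem B.** *Let $\mathcal E$ have HN type $\tau$. Let $\mathcal F$ be a bundle under the Levi factor of a standard parabolic $P'$, and let $\tau'$ be its HN type for that Levi factor. Then $\mathcal E$ has a $P'$-reduction with Levi bundle isomorphic to $\mathcal F$ if and only if $(\tau,0,\tau')$ has a solution. The dimension of the space of such reductions is the largest value of a solution.*

Both follow at once, because HN reductions are unique and the HN type determines the bundle.

Theorem A covers every connected reductive group. Indeed, if $\deg\mathcal E'=\deg\mathcal E+\mu$, the stratum is unchanged on passing to the adjoint group. Twisting then identifies it with a stratum for the quasi-split form [V, §3.2].

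When $M=L=T$, the formula reads $\dim=\langle\rho,\mu+\nu-\nu'\rangle+\max|n|$. For example, take $\mathcal E=\mathcal E'=\mathcal O(1)\oplus\mathcal O$ and $\mu=(m,-m)$ with $m\ge1$. The two Weyl elements give the values $m$ and $2m-1$, so the dimension is $2m-1$.

Section 6 gives a matrix form of Theorem B for vector bundles, and a Mazur inequality for two arbitrary bundles. Section 7 proves Chen's conjecture for all $\mu$ and compares the two stratifications.

The proof stratifies $Y$ by the generic relative position of two flags. This idea comes from Langlands' computation of constant terms of Eisenstein series. The main step is to show that two semistability conditions can be imposed simultaneously without losing dimension.

## 2. Dimension theory and standard facts

A *field* will mean a complete algebraically closed extension of $C$. A *space* is a functor $Y$ from fields to sets, with injective transition maps, such that each $y\in Y(C')$ is defined over a smallest field $C(y)\subset C'$.

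Let $\mathrm{td}(y)$ be the transcendence degree of the residue field of $C(y)$ over that of $C$. Put $\dim Y=\sup_y\mathrm{td}(y)$. Any condition unaffected by field extension cuts out a subspace. The dimension of a union of subspaces is the supremum of their dimensions.

**Lemma 2.1.**

(a) *The points of a diamond $Y$ over $\operatorname{Spd}C$ form a space. If $Y$ is locally spatial and partially proper, then $\dim Y$ is the Krull dimension of $|Y|$.*

(b) *Let $Y\to Z$ be a map of functors. Suppose that $Z$ is a space and each fibre $Y_z$ is a space over $C(z)$. Then $Y$ is a space, and $\dim Y=\sup_z(\mathrm{td}(z)+\dim Y_z)$.*

*Proof.* (a) Compare [B+, §3.2]. Lift $y$ to a perfectoid quasi-pro-étale cover of $Y$. Let $C(y)$ be the completed algebraic closure of the residue field of the lift. A pro-étale space over a geometric point acquires no new points on field extension, so every field of definition of $y$ contains $C(y)$. Transition maps are injective because $Y$ is a v-sheaf.

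In a locally spatial diamond, the generalizations of a point form a chain $|\operatorname{Spa}(C(y),C(y)^+)|$. Here $C(y)^+$ corresponds to a valuation of the residue field of $C(y)$ that is trivial on the residue field of $C$. By partial properness all such valuations occur. The supremum of their ranks is $\mathrm{td}(y)$.

(b) If $y\mapsto z$, every field of definition of $y$ contains $C(z)$. Transcendence degree is additive in towers. ∎

We use the following results, also for Levi subgroups.

**(F1)** Isomorphism classes of $G$-bundles do not depend on the field. Degree gives a bijection from semistable classes to $\Lambda_G$, and the HN type determines the bundle. Every bundle is trivial off any closed point [F]. Gluing at $x$ by a point $g$ of the Grassmannian adds its component $[g]\in\pi_1(G)$ to the degree [CS, Lemma 3.5.5].

**(F2)** A vector bundle with slopes $\ge0$ has $H^1=0$, and its $H^0$ has dimension equal to its degree [FF; B+, §3.3]. If $\mathcal E$ has HN slope $\nu$, then $\dim\operatorname{Aut}\mathcal E=\langle2\rho,\nu\rangle$ [FS, III.5.1].

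**(F3)** Semistability is open in families [FS, III.4.5]. The parabolic reductions of a bundle form a locally spatial diamond [FS, IV.4.2]. In particular $Y(\mathcal E,\mu,\tau')$ is a space.

**(F4)** Let $P=MN$ be a standard parabolic. Suppose the slope of a semistable $M$-bundle is negative on the roots of $N$. Then it is the Levi bundle of a $P$-reduction of a semistable $G$-bundle. This is the basic case of [V, Thm. 1.2]. We need it only after a field extension.

The space $\mathrm{Div}^1=(H^0(\mathcal O(1))\setminus0)/F^\times$ of closed points of $X$ has dimension 1. So does the affine line $O_x/t$. Removing finitely many rational points does not change these dimensions.

The isomorphisms of type $\mu$ between $\mathcal E$ and $\mathcal E'$ off $\infty$ form a torsor over each of two Newton strata. Hence
$$\dim\mathrm{Gr}_\mu(\mathcal E,\mathcal E')+\langle2\rho,\nu'\rangle=\dim\mathrm{Gr}_{\mu^*}(\mathcal E',\mathcal E)+\langle2\rho,\nu\rangle. \tag{3}$$
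The same identity holds for loci defined by any property of the isomorphism class of the modification.

**Lemma 2.2.** *Let $\mathbf A$ be a finite product of diamonds $O_x/t^m$. Every nonempty open $\mathbf U\subset\mathbf A$ has a $C$-point, and $\dim\mathbf U=\dim\mathbf A$.*

*Proof.* The maps $H^0(\mathcal O(1))^m\to H^0(\mathcal O(m))\to O_x/t^m$ are surjective over every field. For the first, sections factor into sections of $\mathcal O(1)$ [FF]. For the second, $H^1(\mathcal O)=0$. Thus $\mathbf A$ is the image of a perfectoid open polydisc, in which $C$-points are dense.

After translating we may assume $0\in\mathbf U$. Then $\mathbf A=\bigcup_j\pi^{-j}\mathbf U$, by continuity of scalar multiplication. ∎

## 3. The local computation

Let $P,Q$ be the standard parabolics with Levi factors $M,L$. Let $w\in W^\Gamma$ be shortest in $W_MwW_L$, and represent it in $G(F)$. By standard properties of shortest representatives,
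$$w^{-1}\Phi_M^+\subset\Phi^+,\qquad w\Phi_L^+\subset\Phi^+,$$
and $H=M\cap{}^wL$ is the standard Levi subgroup with $\Delta_H=\Delta_M\cap w\Delta_L$.

The parabolics $P_1=HB$ and $P_2=H\,{}^wB$ both have Levi factor $H$. Let $N$ be the unipotent radical of $P_1$. Comparing roots gives
$$R:=P\cap{}^wQ=P_1\cap P_2=V\rtimes H,\qquad N=VN'.$$
Here $V$ has roots $(\Phi^+\cap w\Phi^+)\setminus\Phi_H$, and $N'$ has roots $\mathrm{Inv}(w)$. The sum of the roots of $V$ is
$$2\rho_V=\rho+w\rho-2\rho_H. \tag{4}$$
The same comparison gives the following.

> $(\ast)$ The unipotent radical of $P_1\cap M$ is $V\cap M$, and it maps trivially under ${}^wQ\to{}^wL$. The unipotent radical of $P_2\cap{}^wL$ is $V\cap{}^wL$, and it maps trivially under $P\to M$.

Fix $x$ and write $K=K_x$, $O=O_x$. The Iwasawa decompositions for $P_1,P_2$ give $R(K)$-equivariant maps
$$p_1,p_2:G(K)/G(O)\to H(K)/H(O).$$
Put $S_\xi={}^wU(K)e_\xi$. On $S_\xi$ we have $[p_2(g)]=\xi$ in $\pi_1(H)$.

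Let $\zeta$ be a positive multiple of $2\rho^\vee-2\rho_H^\vee$, and put $N_\zeta=\zeta(t)^{-1}N(O)\zeta(t)$. These groups exhaust $N(K)$ as $\zeta$ grows. Put $\Sigma=\sum_{\alpha\in\mathrm{Inv}(w)}\mathbb N\alpha^\vee$.

**Lemma 3.1.**

(a) *$\mathrm{Gr}_\mu\cap S_\eta$ is empty unless $\eta\in\mathrm{Wt}(\mu)$. In that case it has a $C$-point and dimension $\langle\rho,\mu\rangle-\langle w\rho,\eta\rangle$. In particular $\dim\mathrm{Gr}_\mu=\langle2\rho,\mu\rangle$.*

(b) *Given $\gamma$, for all large $\zeta$ and over every field, $N(K)e\cap S_\gamma=V(K)\cdot(N_\zeta e\cap S_\gamma)$.*

(c) *$N(K)e\cap S_\gamma$ is empty unless $\gamma\in\Sigma$. In that case, for large $\zeta$, the space $N_\zeta e\cap S_\gamma$ has a $C$-point and dimension $\langle2\rho_V,\zeta\rangle-\langle w\rho,\gamma\rangle$.*

(d) *$g\in R(K)e$ if and only if $[p_1(g)]=[p_2(g)]$.*

*Proof.* We first transfer the questions to classical affine Grassmannians by folded galleries, as in [GHKR, §6].

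Let $I\subset G(O)$ be the Iwahori subgroup attached to $B$. Take the shortest element of the extended affine Weyl group carrying $e$ to $e_\lambda$. Write it as a reduced word $s_1\cdots s_l$ times an element of length zero. Points of $Ie_\lambda$ correspond bijectively to galleries $z_0=I,z_1,\dots,z_l$ in $G(K)/I$, where $z_{i-1}\ne z_i$ lie in one $s_i$-panel.

Label each $z_i$ by its ${}^wU(K)$-orbit, an element of the extended affine Weyl group. The last label determines which $S_\xi$ contains the point. A panel is a projective line over the residue field, and the labels cut it into one point and its complement. Which label belongs to the single point depends only on the root datum.

So once all labels are fixed, the choices of $z_i$ given $z_{i-1}$ form $\emptyset$, a point, $\mathbb A^1$ or $\mathbb G_m$. The rule is the same for every complete discretely valued field $K$. By Lemma 2.1(b), $Ie_\lambda\cap S_\xi$ has the same nonemptiness and dimension as for the split group over $\mathbb C((t))$. That dimension is also the degree in $q$ of the number of points over $\mathbb F_q((t))$. If the space is nonempty, it has a $C$-point.

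(a) The cell $\mathrm{Gr}_\mu$ is a finite union of $I$-orbits. So (a) follows from the same statement over $\mathbb C$, which is [MV, Thm. 3.2].

(b) Let $v$ be a ${}^wB$-highest vector in a Weyl module of regular highest weight $\chi$. The map $n'\mapsto n'^{-1}v$ is a closed immersion of $N'$. If $n'e\in S_\gamma$, then $n'^{-1}v\in t^{\langle\chi,\gamma\rangle}G(O)v$. Hence $n'$ is bounded, uniformly in the field, and $n'\in N'(O)$ if $\gamma=0$. Since $N=VN'$ and $V(K)$ preserves $S_\gamma$, this proves (b). The bound also holds over $\mathbb F_q((t))$, uniformly for powers $q$ of $p$.

(c) We have $\zeta(t)N_\zeta e=Ie_{-\zeta}$, so we may count points over $\mathbb F_q((t))$. Give integral points volume one. For large $\zeta$, the decomposition $N=VN'$ and the bound in (b) give
$$\#(N_\zeta e\cap S_\gamma)=q^{\langle2\rho_V,\zeta\rangle}a_\gamma,\qquad a_\gamma=\operatorname{vol}\{n'\in N'(K):n'e\in S_\gamma\}.$$
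The Gindikin–Karpelevich formula [Ca, Thm. 3.1] says that
$$\sum_\gamma q^{\langle w\rho,\gamma\rangle}a_\gamma z^\gamma=\prod_{\alpha\in\mathrm{Inv}(w)}\frac{1-q^{-1}z^{\alpha^\vee}}{1-z^{\alpha^\vee}}.$$
The coefficient of $z^\gamma$ on the right vanishes if $\gamma\notin\Sigma$. Otherwise it has a positive limit as $q\to\infty$. This proves (c).

(d) Translating by $R(K)$, we may assume $g=n'e\in S_\gamma$ with $\gamma\in\Sigma$. The character $2\rho-2\rho_H$ of $H$ is positive on $\Sigma\setminus\{0\}$. So $[p_1(g)]=[p_2(g)]$ forces $\gamma=0$, and then $g=e$ by the proof of (b). The converse follows from equivariance. ∎

## 4. Producing semistable bundles

Let $H\subset M$ be any standard Levi subgroups, and let $\tau=(M,\delta)$. For $\theta\in\Lambda_H$, write $\theta\preceq\tau$ if $\theta$ has a lift in $\Lambda(\tau)$.

Suppose $\theta\mapsto\delta$, and let $\lambda$ be any lift of $\theta$. Write $\nu-\lambda^\diamond=\sum_{\alpha\in\Delta_M}c_\alpha\alpha^\vee$. The $c_\alpha$ with $\alpha\notin\Delta_H$ depend only on $\theta$, and $\theta\preceq\tau$ means that they are nonnegative. In that case every lift enters $\Lambda(\tau)$ after subtracting a large multiple of $\sum_{\alpha\in\Delta_H}\alpha^\vee$.

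By the definition of semistability, the degree $\theta$ of any standard parabolic reduction of a semistable $M$-bundle of degree $\delta$ satisfies $\theta\preceq\tau$.

The next lemma is known. The induction in (b) is that of [GL, §2].

**Lemma 4.1.** *Let $\mathcal H$ be a semistable $H$-bundle of degree $\theta$. After a field extension:*

(a) *$\mathcal H$ has a semistable modification of any given type at any given point;*

(b) *if $\theta\preceq\tau$, then $\mathcal H$ is the Levi bundle of a standard parabolic reduction of a semistable $M$-bundle.*

*Proof.* (a) By (3), every unstable Newton stratum has smaller dimension than the Schubert cell.

(b) Induct on $|\Delta_M\setminus\Delta_H|$, the case $H=M$ being trivial. Let $\nu_\theta$ be the slope of $\mathcal H$, and let $\lambda\in\Lambda(\tau)$ lift $\theta$. Then $\nu-\nu_\theta$ is the $W_H$-average of $\nu-\lambda^\diamond$, so it lies in $\mathbb Q_{\ge0}\Delta_M^\vee$. Hence $\langle\rho_M,\nu_\theta\rangle\le0$. Therefore some $\alpha\in\Delta_M\setminus\Delta_H$ has $\langle\alpha,\nu_\theta\rangle\le0$.

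Let $H_1$ have simple roots $\Delta_H\cup\Gamma\alpha$. Then $\mathcal H$ extends to a semistable $H_1$-bundle: use the split extension if $\langle\alpha,\nu_\theta\rangle=0$, and (F4) otherwise. Its degree still lifts to $\lambda$. Apply the induction hypothesis and compose the reductions. ∎

## 5. Proof of the Main Theorem

### Step 1. Invariants of a point

Let $y$ be a point of $Y$, with modified bundle $\mathcal E'$. Off $\infty$, the HN reduction of $\mathcal E$ and the given reduction of $\mathcal E'$ form a section of $\mathcal E\times^G(G/P\times G/Q)$.

Its generic point lies in one $G$-orbit, indexed by a double coset $W_MwW_L$. This coset is $\Gamma$-stable because $X$ is geometrically integral. So its shortest element $w$ lies in $W^\Gamma$. We use the notation of §3 and view $Q$-reductions as ${}^wQ$-reductions. The orbit is $G/R$.

Let $D$ consist of $\infty$ and the finitely many points where the section leaves this orbit. Over the affine scheme $X\setminus D=\operatorname{Spec}A$ we obtain an $R$-reduction $\mathcal R$. It induces a $P_1$-reduction of $\mathcal E$ and a $P_2$-reduction of $\mathcal E'$. These extend over $X$ and refine the two given reductions. Let $\mathcal H$ and $\mathcal H'$ be their Levi bundles.

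The bundle $\mathcal H$ is trivial on $\operatorname{Spec}A$. Since $V$ is unipotent, each trivialization lifts to $\mathcal R$. A trivialization of $\mathcal R$ presents $\mathcal E$ and $\mathcal E'$ by gluing data
$$\omega=(g_x,g_x')_{x\in D},\qquad g_x,g_x'\in G(K_x)/G(O_x).$$
Here $(g_\infty,g_\infty')$ has relative position $\mu$, and $g_x=g_x'$ for $x\ne\infty$. The bundles $\mathcal H$ and $\mathcal H'$ are glued from $p_1(g_x)$ and $p_2(g_x')$. The elements
$$\epsilon_x=[p_2(g_x')]-[p_1(g_x)]\in\pi_1(H)$$
do not depend on the trivialization.

For any such gluing data, the section stays in the orbit at $x\neq\infty$ exactly when $g_x\in R(K_x)e$. By Lemma 3.1(d), this means $\epsilon_x=0$. Put $\theta=\deg\mathcal H$. By the definition of $D$ and by semistability of the two Levi bundles,
$$\epsilon_x\ne0\ \ (x\ne\infty),\qquad\theta\preceq\tau,\qquad w^{-1}\Big(\theta+\sum_x\epsilon_x\Big)\preceq\tau'. \tag{5}$$

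In Steps 2–4 we fix data $\sigma=(w,D,\mathcal H,(\epsilon_x))$ satisfying (5), with $\mathcal H$ taken up to isomorphism. We work over a field of definition of $D$, which we rename $C$. Let $Y_\sigma$ be the locus with these invariants.

### Step 2. A space of gluing data

Choose $h_x\in H(K_x)$, for $x\in D$, presenting $\mathcal H$. Let $\Omega^\infty$ be the set of all gluing data $\omega$ as above with $p_1(g_x)=h_xe$ and with invariants $\epsilon_x$. Let $\Omega\subset\Omega^\infty$ be the subspace where $g_x\in h_xN_\zeta e$ for all $x$.

Define the *index* $((\gamma_x),\eta)$ of $\omega$ by
$$h_x^{-1}g_x\in S_{\gamma_x},\qquad h_\infty^{-1}g_\infty'\in S_{\gamma_\infty+\eta}.$$
Given $g_\infty$, the choices of $g_\infty'$ with a given $\eta$ form a translate of $\mathrm{Gr}_\mu\cap S_\eta$. By Lemma 3.1, the indices occurring in $\Omega^\infty$ are exactly those with
$$\gamma_x\in\Sigma,\qquad\eta\in\mathrm{Wt}(\mu),\qquad\gamma_\infty+\eta\mapsto\epsilon_\infty,\qquad\gamma_x\mapsto\epsilon_x\ \ (x\ne\infty).$$
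There are finitely many, because $2\rho-2\rho_H$ is positive on $\Sigma\setminus\{0\}$.

Take $\zeta$ large. Then $\Omega^\infty=\prod_xV(K_x)\cdot\Omega$. With $\gamma=\sum\gamma_x$, the piece of $\Omega$ with a given index has a $C$-point and dimension
$$|D|\langle2\rho_V,\zeta\rangle+\langle\rho,\mu\rangle-\langle w\rho,\eta+\gamma\rangle. \tag{6}$$

Put
$$\mathcal K=\prod_{x\in D}h_x\zeta(t)^{-1}R(O_x)\zeta(t)h_x^{-1},\qquad\mathcal K_V=\mathcal K\cap\prod_xV(K_x).$$
The group $\mathcal K$ preserves $\Omega$. Conversely, an element of $\prod_xR(K_x)$ that carries one point of $\Omega$ into $\Omega$ lies in $\mathcal K$. Indeed, its $H$-component fixes each $h_xe$, and its $V$-component then lies in $\prod_x h_xN_\zeta h_x^{-1}$.

Let $\mathcal V$ be the twist of $V$ by the $H$-bundle glued from the elements $h_x\zeta(t)^{-1}$. Filter $V$ by $\zeta$-weights $j>0$, with graded pieces $\mathfrak v_j$. The graded pieces of $\mathcal V$ are the vector bundles $(\mathcal H\times^H\mathfrak v_j)(jD)$. We take $\zeta$ so large that all their slopes are positive. By (F2), $H^1(X,\mathcal V)$ is trivial. Therefore, over every field,
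$$\prod_xV(K_x)=V(A)\,\mathcal K_V,\qquad\dim H^0(X,\mathcal V)=\langle2\rho_V,\theta+|D|\zeta\rangle. \tag{7}$$

Each $\omega\in\Omega^\infty$ defines a $G$-bundle $\mathcal E_\omega$ with a $P$-reduction, and a $G$-bundle $\mathcal E'_\omega$ with a ${}^wQ$-reduction. Call $\omega$ *good* if both Levi bundles are semistable. By (5), the reductions then have types $\tau$ and $\tau'$. Goodness is invariant under $R(A)$, which only changes the trivialization.

### Step 3. Semistability costs no dimension

**Claim.** *If $\mathcal H$ is semistable and $\Omega\ne\emptyset$, then the good locus $\Omega^{\rm good}\subset\Omega$ has a $C$-point, and $\dim\Omega^{\rm good}=\dim\Omega$.*

Let $H_{\rm sc}$ be the simply connected cover of the derived group of $H$. Let $\mathcal K_H\subset\mathcal K$ be the image of $\prod_xh_xH_{\rm sc}(O_x)h_x^{-1}$. We first show that for every $\omega\in\Omega$, the orbit $\mathcal K_V\mathcal K_H\,\omega$ contains a good point after a field extension.

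The bundle $\mathcal H'$ attached to $\omega$ is a modification of $\mathcal H$ along $D$. At each $x$, the group $\mathcal K_H$ acts transitively on the modifications of a given type. Apply Lemma 4.1(a) at one point of $D$ after another. This gives $k\in\mathcal K_H$ such that the bundle $\mathcal H'$ attached to $k\omega$ is semistable. Acting further by $\prod_x V(K_x)$ changes neither $\mathcal H$ nor $\mathcal H'$.

Every $(P_1\cap M)$-bundle with Levi bundle $\mathcal H$ is trivial on $\operatorname{Spec}A$, compatibly with the trivialization of $\mathcal H$. So all such bundles arise from $k\omega$ by the action of $\prod_x(V\cap M)(K_x)$. By (5) and Lemma 4.1(b), some element $v_1$ of this group makes the $M$-bundle semistable. In the same way, some $v_2\in\prod_x(V\cap{}^wL)(K_x)$ makes the ${}^wL$-bundle semistable.

By $(\ast)$, neither element affects the other Levi bundle. Hence $v_1v_2k\omega$ is good. By (7), we can write $v_1v_2=v_0v$ with $v_0\in V(A)$ and $v\in\mathcal K_V$. Then $vk\omega$ is good, as required.

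By Gauss decomposition over local rings, $\mathcal K_V\mathcal K_H$ is the image of a fixed finite product of conjugated root subgroups, each a copy of some $O_x$. Since $\Omega$ is bounded, their action depends only on the parameters modulo some $t^m$. We obtain a diamond $\mathbf A$ as in Lemma 2.2 whose points act on $\Omega$ by bijections.

For each $\omega$, Beauville–Laszlo gluing gives families of $M$-bundles and ${}^wL$-bundles over $\mathbf A_{C(\omega)}$. The set $\{a:a\omega\text{ is good}\}$ is open by (F3), and we have just shown it is nonempty. By Lemma 2.2 it has a $C(\omega)$-point and dimension $\dim\mathbf A$. Taking $\omega\in\Omega(C)$ gives a good $C$-point.

Now let $Z=\{(a,\omega):a\omega\text{ is good}\}$. Projection to $\omega$ gives $\dim Z=\dim\mathbf A+\dim\Omega$. The map $(a,\omega)\mapsto a\omega$ onto $\Omega^{\rm good}$ has all fibres isomorphic to $\mathbf A$. So also $\dim Z=\dim\mathbf A+\dim\Omega^{\rm good}$. This proves the claim.

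### Step 4. The dimension of $Y_\sigma$

Let $\widetilde Y$ parametrize a point of $Y_\sigma$ together with a trivialization of $\mathcal R$ whose gluing data lie in $\Omega$.

The map $\widetilde Y\to\Omega$ has image $\Omega^{\rm good}$. Its fibre over a good $\omega$ is $\operatorname{Isom}(\mathcal E_\omega,\mathcal E)$, because the $P$-reduction of $\mathcal E_\omega$ is its HN reduction. This fibre has dimension $\langle2\rho,\nu\rangle$.

The map $\widetilde Y\to Y_\sigma$ is surjective over every field. Indeed, every point has gluing data in $\Omega^\infty$, and $\Omega^\infty=V(A)\Omega$ by (7). By Step 2, its fibres are torsors under
$$R(A)\cap\mathcal K=H^0(X,\mathcal V)\rtimes\operatorname{Aut}\mathcal H.$$
Comparing the two maps gives
$$\dim Y_\sigma=\dim\Omega^{\rm good}+\langle2\rho,\nu\rangle-\langle2\rho_V,\theta+|D|\zeta\rangle-\dim\operatorname{Aut}\mathcal H.$$
By (6),
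$$\dim Y_\sigma\le\max_{\text{indices}}\Big(\langle\rho,\mu+2\nu\rangle-\langle w\rho,\eta+\gamma\rangle-\langle2\rho_V,\theta\rangle\Big). \tag{8}$$
If $\mathcal H$ is semistable and some index occurs, then Step 3 shows that equality holds and that $Y_\sigma$ has a $C$-point.

### Step 5. Moving the points of $D$

Let $k=|D|-1$, and take an index occurring for $\sigma$. Since $\gamma_x\neq0$ for $x\ne\infty$, we can write $\gamma=\sum n_\alpha\alpha^\vee$ with $|n|\ge k$. Lift $\theta$ to $\lambda\in\Lambda$ and define $\lambda'$ by (1). Subtract a large multiple of $\sum_{\alpha\in\Delta_H}\alpha^\vee$ from both $\lambda$ and $w\lambda'$. By (5), this gives a solution.

By (4), the expression maximized in (8) equals $d-|n|$. Order $D\setminus\{\infty\}$ and map to $(\mathrm{Div}^1)^k$. Lemma 2.1(b) shows that varying $D$ adds at most $k\le|n|$ dimensions. Thus $Y$ is empty if there is no solution, and otherwise $\dim Y\le\max d$.

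Conversely, take a solution. List the roots $\alpha$, with multiplicities $n_\alpha$, as $\alpha_1,\dots,\alpha_k$, where $k=|n|$. Let $\mathcal H$ be semistable of degree $\lambda$. Take any distinct points $x_1,\dots,x_k\ne\infty$ over any field, and put $\epsilon_{x_i}=\alpha_i^\vee$ and $\epsilon_\infty=\eta$.

These data satisfy (5), and the index with $\gamma_{x_i}=\alpha_i^\vee$ and $\gamma_\infty=0$ occurs. By Step 4, $Y_\sigma$ has a rational point and dimension at least $d-k$. Choosing the $x_i$ over $C$ gives a $C$-point of $Y$. Letting them vary gives $\dim Y\ge d$. ∎

The proof gives a refinement, used in §7. The $Q$-reduction of $\mathcal E'$ induces one of $\mathcal E$, which agrees with it off $\infty$. On the piece of $\Omega$ with a given index, this induced reduction has degree $w^{-1}(\lambda+\gamma)=\lambda'-w^{-1}\eta$. Restricting Steps 4 and 5 to the relevant pieces gives:

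**Proposition 5.1.** *For $\beta\in\Lambda_L$, consider the locus in $Y$ where the induced $Q$-reduction of $\mathcal E$ has degree $\beta$. Its dimension is at most the largest value of a solution with $\lambda'-w^{-1}\eta\mapsto\beta$.*

## 6. Two explicit consequences

### 6.1 Vector bundles

Write $[\mathcal F]=(\operatorname{rk}\mathcal F,\deg\mathcal F)$. The following criterion has the shape of Green's formula for Hall algebras.

**Corollary 6.1.** *Let $\mathcal E$ be a vector bundle with HN graded pieces $\mathcal E_1,\dots,\mathcal E_r$, in order of decreasing slope. Let $\mathcal G_1,\dots,\mathcal G_s$ be nonzero semistable bundles, in any order. Then $\mathcal E$ has an increasing filtration with successive quotients $\mathcal G_1,\dots,\mathcal G_s$ if and only if there is an $r\times s$ matrix of vectors $a_{ij}=(r_{ij},d_{ij})\in\mathbb Z^2$ such that:*

1. *$r_{ij}\ge0$, and $d_{ij}\ge0$ whenever $r_{ij}=0$;*
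2. *row $i$ sums to $[\mathcal E_i]$, and column $j$ sums to $[\mathcal G_j]$;*
3. *every initial partial sum of a row or column lies on or below the line through $0$ and its total sum.*

To classify sequences $0\to\mathcal D\to\mathcal E\to\mathcal F\to0$, take for the $\mathcal G_j$ the HN pieces of $\mathcal D$ followed by those of $\mathcal F$.

*Proof.* Suppose the filtration exists. Let $a_{ij}$ be the class of the $(i,j)$-th bigraded piece for it and the HN filtration. These pieces are coherent sheaves, which gives (1) and (2). The partial sums are classes of subsheaves of semistable bundles, which gives (3).

Conversely, take such a matrix. The cells of positive rank, read row by row, are the blocks of a Levi subgroup $H$. Let $w$ carry the column-by-column order to this order. It is shortest in its double coset.

Suppose $r_{ij}=0<d_{ij}$. By (3), there is an earlier cell of positive rank in its row, and another in its column. Let $(i,j_0)$ and $(i_0,j)$ be the nearest ones. Define $\theta\in\Lambda_H$ from the degrees $d_{ij}$ by moving each such degree to $(i,j_0)$. Define $\theta'$ by moving it to $(i_0,j)$ instead.

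Condition (3) gives $\theta\preceq\tau$ and $w^{-1}\theta'\preceq\tau'$, where $\tau'$ is the type of $(\mathcal G_j)$. Since $i_0<i$ and $j_0<j$, the difference $\theta'-\theta$ is a sum of coroots of inversions of $w$. Lifting as in Step 5 gives a solution for $(\tau,0,\tau')$. ∎

The three simpler conditions proposed in [H1, §1.2] do not suffice. They hold for $\mathcal D=\mathcal O(-1)^2$, $\mathcal E=\mathcal O(3)^2\oplus\mathcal O^2$ and $\mathcal F=\mathcal O(6)\oplus\mathcal O(2)$. But every map $\mathcal O(3)^2\to\mathcal F$ has a nonzero kernel of degree $\ge0$, which cannot embed in $\mathcal D$.

### 6.2 Mazur's inequality for two bundles

**Corollary 6.2.** *Let $\mathcal E,\mathcal E'$ have HN types $\tau,\tau'$ and slopes $\nu,\nu'$, with $\deg\mathcal E'=\deg\mathcal E+\mu$. Each of the following implies the next:*

1. *$\lfloor\tau'\rfloor-\lfloor\tau\rfloor$ is the image of an element of $\mathrm{Wt}(\mu)$;*
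2. *$\mathrm{Gr}_\mu(\mathcal E,\mathcal E')\ne\emptyset$;*
3. *$\nu'-\nu$ lies in the convex hull of $W\mu^\diamond$.*

*If $G$ is split and both bundles are induced from $T$, the three conditions are equivalent.*

In general (3) does not imply (2), even for $\mathrm{GL}_n$ [H3, §1.1].

*Proof.* Condition (1) gives a solution with $w=1$. In the last assertion $\lfloor\tau\rfloor=\nu$ and $\lfloor\tau'\rfloor=\nu'$, so (3) implies (1).

For (2)$\Rightarrow$(3) we adapt Wielandt's proof of Lidskii's inequalities. Take a solution and put
$$\Psi=\{\alpha\in\Phi:\langle\alpha,\nu\rangle\le0\le\langle\alpha,w\nu'\rangle\}.$$
This set contains $\Phi_M^+$, $-w\Phi_L^+$ and $-\mathrm{Inv}(w)$. Averaging equation (1) over $\Gamma$ gives $\eta^\diamond\in w\nu'-\nu+\mathbb Q_{\ge0}\Psi^\vee$.

Let $\chi=v\chi^+$ be any character, with $v\in W$ and $\chi^+$ dominant. Consider the compact convex set
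$$\Pi=\{\psi\in\operatorname{conv}(W\chi):\ \langle\psi,\nu\rangle\le\langle\chi,\nu\rangle,\ \ \langle\psi,w\nu'\rangle\ge\langle\chi,\nu'\rangle\}.$$
The Schubert varieties $\overline{B^-vB/B}$ and $\overline{BvB/B}$ have intersection number 1. So the first meets the $w$-translate of the second, and the intersection contains a $T$-fixed point $v_1\in W$. Then $v_1\ge v\ge w^{-1}v_1$ in the Bruhat order. Hence $v_1\chi^+\in\Pi$, so $\Pi$ is nonempty.

Choose $\psi\in\Pi$ maximizing $\langle\psi,w\nu'-\nu\rangle$. By averaging, we may take it $W_H$-invariant. Then $\langle\psi,\alpha^\vee\rangle\ge0$ for all $\alpha\in\Psi$. For $\alpha\in\Phi_H$ the pairing is zero, and for the other roots a negative pairing would make $s_\alpha\psi$ a better point of $\Pi$. Therefore
$$\langle\chi,\nu'-\nu\rangle\le\langle\psi,w\nu'-\nu\rangle\le\langle\psi,\eta^\diamond\rangle\le\langle\chi^+,\mu^\diamond\rangle.$$
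As $\chi$ was arbitrary, this proves (3). ∎

## 7. The weakly admissible locus

Let $\mathcal E_0$ be semistable of slope $\nu_0$. Call a parabolic reduction of $\mathcal E_0$ *neutral* if its slope is $\nu_0$. Its Levi bundle is then semistable. These are the reductions that come from the underlying isocrystal.

A $Q$-reduction of degree $\beta$ is *destabilizing* if $\langle\chi,\beta\rangle>0$ for some dominant $F$-character $\chi$ of $Q/Z_G$. A modification of $\mathcal E_0$ is *weakly admissible* if no neutral reduction induces a destabilizing reduction of the modified bundle [V, §4].

Let $\mathcal E$ have HN type $\tau=(M,\delta)$ and slope $\nu$. By [V], or by Theorem A, the stratum $\mathrm{Gr}_\mu(\mathcal E_0,\mathcal E)$ is nonempty exactly when $\deg\mathcal E=\deg\mathcal E_0+\mu$ and
$$\nu_0+\mu^\diamond-\nu=\sum_{\alpha\in\Delta}c_\alpha\alpha^\vee\qquad\text{with all }c_\alpha\ge0.$$
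It is *Hodge–Newton indecomposable* if moreover $c_\alpha>0$ for all $\alpha\notin\Delta_M$. In this section, two loci *meet* if they share a point over some field.

**Theorem C.** *For arbitrary $\mu$, a nonempty stratum $\mathrm{Gr}_\mu(\mathcal E_0,\mathcal E)$ meets the weakly admissible locus if and only if it is Hodge–Newton indecomposable. In that case, its points that are not weakly admissible form a subspace of strictly smaller dimension.*

*Proof.* Suppose $c_\alpha=0$ for some $\alpha\notin\Delta_M$. Let $Q$ be the maximal parabolic omitting $\Gamma\alpha$, and let $\chi$ be a nonzero dominant $F$-character of $Q/Z_G$. The HN reduction of $\mathcal E$ gives a $Q$-reduction of $\chi$-degree $\langle\chi,\nu\rangle>0$. By Lemma 3.1(a), the corresponding reduction of $\mathcal E_0$ has $\chi$-degree at least $\langle\chi,\nu-\mu^\diamond\rangle=0$. By semistability it is neutral. So no point of the stratum is weakly admissible.

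Now suppose the stratum is indecomposable. By (3), it suffices to prove the dimension inequality on the reversed stratum $\mathrm{Gr}_{\mu^*}(\mathcal E,\mathcal E_0)$. That stratum has dimension $\langle2\rho,\mu\rangle$, by the solution with $w=1$, $\eta=-\mu$ and $\lambda'=\lambda-\mu$.

Let $\tau'=(L,\delta')$ be one of the finitely many types of neutral reductions of $\mathcal E_0$. Take any solution for $(\tau,\mu^*,\tau')$, and write
$$\nu_0-w\lambda'^\diamond=\sum_{\alpha\in w\Delta_L}m_\alpha\alpha^\vee,\qquad m_\alpha\ge0.$$
Put $u=w_Hw_M$. Then $u\rho=\rho-2\rho_M+2\rho_H$, and
$$u\Phi^+=(\Phi^+\setminus\Phi_M)\cup\Phi_H^+\cup(\Phi_M^-\setminus\Phi_H).$$
This positive system contains $w\Delta_L$ and $\mathrm{Inv}(w)$.

Since $\langle2\rho,\nu\rangle=\langle2\rho-2\rho_M,\lambda\rangle$, formula (2) becomes
$$d=\langle\rho,\mu\rangle+\langle u\rho,\lambda\rangle+\sum m_\alpha+|n|.$$
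Substituting (1), we obtain
$$\langle2\rho,\mu\rangle-d=\langle\rho,\mu+u^{-1}\eta\rangle+\sum m_\alpha\big(\langle u\rho,\alpha^\vee\rangle-1\big)+\sum n_\alpha\big(\langle u\rho,\alpha^\vee\rangle-1\big).$$
Every term on the right is nonnegative. For the first term, this holds because $-\eta\in\mathrm{Wt}(\mu)$.

Suppose $d=\langle2\rho,\mu\rangle$. Then $\eta=-u\mu$, and every root with $m_\alpha>0$ or $n_\alpha>0$ lies in $u\Delta$. The element $u$ acts trivially modulo the span of $\Phi_M^\vee$. So, modulo that span, (1) gives
$$\sum_{\alpha\in\Delta}c_\alpha\alpha^\vee\equiv u^{-1}\Big(\sum m_\alpha\alpha^\vee+\sum n_\alpha(\alpha^\vee)^\diamond\Big).$$
The right side is a combination of simple coroots $\alpha^\vee$ with $u\alpha$ in the $\Gamma$-stable set $w\Delta_L\cup\mathrm{Inv}(w)$. Indecomposability therefore forces
$$w^{-1}u\alpha\in\Phi_L\cup\Phi^-\qquad\text{for every }\alpha\in\Delta\setminus\Delta_M.$$
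The same holds for $\alpha\in\Delta_M$, because then $u\alpha\in\Phi_H\cup\Phi_M^-$.

Hence $w^{-1}u\in W_Lw_G$, and so $w^{-1}\eta\in W_L\mu^*$. The image of $\lambda'-w^{-1}\eta$ in $\Lambda_L$ is then $\delta'-\mu^*$. This degree is not destabilizing, since $\langle\chi,\delta'-\mu^*\rangle=-\langle\chi,\mu^*\rangle\le0$.

By Proposition 5.1, the locus in $Y(\mathcal E,\mu^*,\tau')$ where the induced reduction of $\mathcal E$ is destabilizing has dimension less than $\langle2\rho,\mu\rangle$. The images of these finitely many loci cover all points that are not weakly admissible. ∎

Nguyen–Viehmann [NV, §3] attach to each modification of $\mathcal E_0$ a canonical neutral reduction, to a standard parabolic $Q=LN_Q$. It is characterized by two properties. The induced modification of its Levi bundle is weakly admissible, and the resulting degree $\beta\in\Lambda_L$ has slope positive on the roots of $N_Q$. The pairs $(L,\beta)$ with this positivity index the *HN strata* of $\mathrm{Gr}_\mu$. We can now carry out the comparison of stratifications proposed in [H1, §1.2].

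**Theorem D.** *The HN stratum $(L,\beta)$ meets $\mathrm{Gr}_\mu(\mathcal E_0,\mathcal E)$ if and only if there are a neutral $Q$-reduction of $\mathcal E_0$ with Levi bundle $\mathcal F_0$, an $L$-dominant $\eta\in\mathrm{Wt}(\mu)$, and an $L$-bundle $\mathcal F$ of degree $\beta$, such that:*

1. *the stratum $\mathrm{Gr}_\eta(\mathcal F_0,\mathcal F)$ for $L$ is nonempty and Hodge–Newton indecomposable;*
2. *the pair $(\mathcal E,\mathcal F)$ satisfies the criterion of Theorem B.*

*Proof.* Given a point of the intersection, let $\eta$ and $\mathcal F$ be the type and the result of the induced Levi modification. Then $\eta\in\mathrm{Wt}(\mu)$ by Lemma 3.1(a). The two conditions follow from Theorems C and B.

Conversely, trivialize the neutral reduction at $\infty$ and choose $y\in\mathrm{Gr}_\mu\cap U(K_\infty)e_\eta$. By Lemma 3.1(a) for $L$, its projection to the Grassmannian of $L$ has a type $\eta'\ge\eta$. Condition (1) remains true for $\eta'$. By Theorem C, after extending the field and translating $y$ by $L(O_\infty)$, this projection is weakly admissible and produces $\mathcal F$.

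The $N_Q(K_\infty)$-orbit of $y$ produces every $Q$-bundle with Levi bundle $\mathcal F$. Let $\mathcal N$ be the twist of $N_Q$ by the neutral reduction. Its graded pieces are semistable of slope zero, so $H^1(X,\mathcal N)$ is trivial. Hence
$$N_Q(K_\infty)=\mathcal N(X\setminus\infty)\,N_Q(O_\infty).$$
So the orbit $N_Q(O_\infty)y\subset\mathrm{Gr}_\mu$ already produces all these $Q$-bundles. By condition (2), one of them induces $\mathcal E$. The corresponding point lies in both strata. ∎
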